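\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\Z{{\bf Z}}\def\R{{\bf R}}\def\C{{\bf C}}\def\P{{\bf P}}
\newcommand{\head}[1]{\vskip 0.1in\noindent{\bf #1 }}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\LARGE Symplectic surgery and large $N$ duality\\[4pt] for Calabi-Yau 3-folds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\tableofcontents

\section{Introduction}

A small transition contracts disjoint rational curves $\Gamma_i$ with normal bundle ${\cal O}(-1)^2$ in a Calabi-Yau 3-fold $M$, and then smooths the resulting nodes. In the new manifold $M_e$, each $\Gamma_i$ is replaced by a Lagrangian sphere $L_i$. Li and Ruan \cite{LR} proved that
\begin{equation}\label{LR}
\Psi^{M_e}_{(A,g)}=\sum_{\varphi(B)=A}\Psi^M_{(B,g)}\qquad(A\neq0).
\end{equation}
Here $\Psi$ is the Gromov-Witten invariant and $\varphi:H_2(M)\to H_2(M_e)$ is the natural surjection. Their aim was to carry invariants, and ultimately mirror symmetry, through Reid's conjectural web of Calabi-Yau 3-folds. A path in that web uses transitions in both directions, but (\ref{LR}) can be used in only one. It gives a sum of invariants of $M$, not the summands.

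This paper treats two questions. How can the summands be recovered on $M_e$? How much information is lost in the sum?

For the first question, Diaconescu and Florea \cite{DF} proposed a compact version of the large $N$ duality of Gopakumar and Vafa \cite{GV}. The closed curves of $M$ should be counted by curves in $M_e$ with boundary on the spheres, coupled to $U(N_i)$ Chern-Simons theory on $L_i$. We prove this in all genera for every symplectic small transition, with the curves counted as in Ekholm and Shende \cite{ES1,ES2}. For the second question, we show that the lost information can contain all colored HOMFLYPT polynomials of any link. It can therefore contain the $SU(n)$ Witten-Reshetikhin-Turaev invariants of any closed oriented 3-manifold.

\head{Definition 1.1:}{\it A symplectic CY 3-fold is a compact symplectic 6-manifold with $c_1=0$. If it has boundary, we fix a homotopy class of tame almost complex structures for which the boundary is strictly pseudoconvex, and we use only these.}
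\vskip 0.1in

Homology is taken modulo torsion. Let $(M_e,\omega)$ be a symplectic CY 3-fold, and let $L=\bigsqcup L_i$ be a finite union of disjoint oriented Lagrangian spheres in its interior. Let $M$ be the resolution along $L$ (Section 2). We assume that some class in $H^2(M,\R)$ is positive on every $\Gamma_i$. Then $M$ is a symplectic CY 3-fold. Every projective conifold transition is of this form.

We write
$$Z_M=\sum_B Z_{M,B}(z)\,Q^B$$
for the Gromov-Witten partition function of $M$, divided by the known contribution of the covers of the $\Gamma_i$. Thus $Z_M$ is the exponential of the generating series of the $\Psi^M_{(B,g)}$ with $\varphi(B)\ne0$. The genus is recorded by the variable $z=q^{1/2}-q^{-1/2}$, in the convention of \cite{ES2}. Powers of $q$ are expanded as power series in $z$.

Let $N\in H^2(M,\Z)$ and put $N_i=N(\Gamma_i)$. On $M_e$, the class $N$ is a relative 4-cycle with boundary $\sum N_iL_i$. In Section 4 we define the open partition function
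$$Z^N_{M_e,L}=\sum_{A\in H_2(M_e)}Z^N_A(z)\,T^A.$$
It counts curves with boundary on $L$. A boundary link in $L_i$ is weighted by its HOMFLYPT polynomial at $a=q^{N_i/2}$, which for $N_i>0$ is its $U(N_i)$ Chern-Simons expectation value.

\head{Theorem A}{\it For every $N\in H^2(M,\Z)$ and $A\in H_2(M_e)$,
\begin{equation}\label{A}
Z^N_A(z)=\sum_{\varphi(B)=A}q^{N(B)}\,Z_{M,B}(z).
\end{equation}
The sum on the right is finite.}
\vskip 0.1in

At $a=1$ every nonempty link has HOMFLYPT polynomial zero. So the case $N=0$ is (\ref{LR}). The other values of $N$ supply the converse.

\head{Corollary A.1:}{\it Fix $A$. The series $Z^N_A$ for finitely many $N$ determine every $Z_{M,B}$ with $\varphi(B)=A$. Hence the open invariants of $(M_e,L)$ determine all Gromov-Witten invariants of $M$ in nonzero classes.}
\vskip 0.1in

Now let $K=K_1\cup\dots\cup K_m$ be a framed oriented link in $S^3$. For partitions $\lambda=(\lambda_1,\dots,\lambda_m)$, let $P_{K,\lambda}(a,q)$ be its framed colored HOMFLYPT polynomial. The empty link has value $1$, and the $0$-framed unknot with color $\mu$ has value
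\begin{equation}\label{dim}
d_\mu(a,q)=\prod_{x\in\mu}\frac{aq^{c(x)/2}-a^{-1}q^{-c(x)/2}}{q^{h(x)/2}-q^{-h(x)/2}}.
\end{equation}
Here $c(x)$ and $h(x)$ are the content and hook length of the box $x$.

\head{Theorem B}{\it There is a symplectic CY 3-fold $Y_K$ with boundary, containing disjoint rational curves $\Gamma_0,\dots,\Gamma_m$ with normal bundle ${\cal O}(-1)^2$, with the following properties.

(i) Put $a_i=Q^{\Gamma_i/2}$. There are signed monomials $x_i=\pm Q^{B_i}$, where $B_1,\dots,B_m,\Gamma_0,\dots,\Gamma_m$ is a basis of $H_2(Y_K,\R)$, such that
\begin{equation}\label{B}
Z_{Y_K}=\sum_{\lambda}P_{K,\lambda}(a_0,q)\prod_{i=1}^m d_{\lambda_i}(a_i,q)\,x_i^{|\lambda_i|}.
\end{equation}

(ii) After the small transition along the $\Gamma_i$, all Gromov-Witten invariants in nonzero classes vanish.}
\vskip 0.1in

The left side of (\ref{B}) counts closed curves only. No Lagrangian enters its definition.

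\head{Corollary B.1:}{\it Let $K^{(k)}$ be obtained by replacing each component of $K$ by $k$ parallel copies. The Gromov-Witten invariants of $Y_{K^{(k)}}$ determine $P_{K,\lambda}$ whenever each $\lambda_i$ has at most $k$ rows.}
\vskip 0.1in

Fix integers $r>n\ge2$. The $SU(n)$ Witten-Reshetikhin-Turaev invariant at level $r-n$ of the surgery $S^3_K$ is
$$\tau(S^3_K)=F_K\,F_{U_+}^{-\sigma_+}F_{U_-}^{-\sigma_-}.$$
Here $F_K$ is the sum over the Weyl alcove recalled in Section 5, and $U_\pm$ is the unknot with framing $\pm1$. The numbers $\sigma_\pm$ count the positive and negative eigenvalues of the linking matrix $(b_{ij})$.

Let $Z_{\bf d}$ be the coefficient of $x_1^{d_1}\cdots x_m^{d_m}$ in $Z_{Y_K}$ at $a_0=\dots=a_m=q^{n/2}$. It is a Laurent polynomial in $q^{1/2}$.

\head{Corollary B.2:}{\it At $q^{1/2n}=e^{\pi i/nr}$,
\begin{equation}\label{WRT}
F_K=\lim_{d\to\infty}\Big(\frac{(n-1)!\,r^{n-1}}{d^{\,n-1}}\Big)^{m}
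\sum_{d\le d_1,\dots,d_m<d+n}q^{-\frac1{2n}\sum b_{ij}d_id_j}\,Z_{\bf d}.
\end{equation}
Thus the $SU(n)$ invariants of any closed oriented 3-manifold, for all $n$ and all levels, are large degree asymptotics of the closed curve counts of a single symplectic CY 3-fold.}
\vskip 0.1in

The proofs use two almost complex structures on $M_e$. For the first, which is close to the nodal degeneration, no curve of bounded area comes near $L$ (Theorem 3.2). The remaining curves are exactly the curves of $M$ other than covers of the $\Gamma_i$. The second is defined on a plumbing of spheres along $K$. Its only curves of small area are covers of $m$ annuli (Theorem 3.3). Invariance of the open count identifies the two answers.

We rely heavily on Ekholm and Shende. The skein-valued count, its invariance and the contribution of an annulus are theirs \cite{ES1,ES2,ES3}. So is the idea of comparing the two sides by degenerating around the sphere, which they used for conormal Lagrangians in $T^*S^3$ to prove the Ooguri-Vafa formula \cite{OV}. Two things are added here. One is the passage to several spheres in an arbitrary symplectic CY 3-fold, where no single sphere need bound. The other is the closed curve formula for arbitrary links. For unknots and Hopf links, closing the conormals up to spheres is the toric construction of \cite{AMV,DFG}. Plumbings of spheres along circles appear in \cite{SW}.

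These results fall short of the conjectures that motivated \cite{LR}. We prove neither the connectedness of the web nor the mirror surgery conjecture. We also do not know whether $Y_K$ embeds in a closed symplectic CY 3-fold.

Section 2 describes the surgeries, and Section 3 contains the two compactness theorems. Section 4 defines the open invariants. The main theorems are proved in Section 5.

\section{Small transitions and plumbings}

\subsection{The resolution}

Let $C=\{\sum w_j^2=0\}\subset\C^4$. The punctured cone $C\setminus0$ is symplectomorphic to $T^*S^3\setminus S^3$, in such a way that real dilations correspond to scalings of the cotangent fibers \cite{STY}. So $T^*S^3\setminus S^3$ has an integrable compatible complex structure $J_C$ which is invariant under fiber scaling.

Choose disjoint Weinstein neighborhoods $\{|p|\le\rho\}$ of the $L_i$. Collapse each $L_i$ to a node and take a small resolution. This defines $M$, together with an identification
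$$M^\circ:=M_e\setminus L=M\setminus\Gamma,\qquad \Gamma=\bigsqcup\Gamma_i.$$
Since $\Gamma$ has real codimension four, $H_2(M^\circ)=H_2(M)$ and $H^2(M^\circ)=H^2(M)$. In particular $c_1(M)=0$. The map $\varphi$ is induced by the inclusion $M^\circ\subset M_e$. Duality gives
\begin{equation}\label{dual}
H^2(M,\Z)=H_4(M_e,L\cup\partial M_e;\Z).
\end{equation}
If $N$ corresponds to a chain whose boundary on $L$ is $\sum n_iL_i$, then $N(\Gamma_i)=\pm n_i$. The two small resolutions of a node give opposite signs. We choose the one which gives the plus sign.

On $M^\circ$ the form $\omega$ agrees near each node with the restriction of the standard form of $\C^4$. It therefore extends to a smooth closed form $\bar\omega$ on $M$, and $\bar\omega(B)=\omega(\varphi(B))$.

\head{Definition 2.1:}{\it An almost complex structure $J$ on $M$ is conical if it is $\omega$-compatible on $M^\circ$ and is the complex structure of the resolved cone over each $\{|p|\le\rho\}$.}
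\vskip 0.1in

Take a class which is positive on every $\Gamma_i$. Represent it by a closed form $\sigma$ which near $\Gamma_i$ is a positive multiple of the pullback of the Fubini-Study form. Let $J$ be conical. Near $\Gamma$ the form $\bar\omega+\delta\sigma$ is K\"ahler for all $\delta>0$, because the resolved cone embeds in $\C^4\times\P^1$. Elsewhere it tames $J$ for small $\delta$, by compactness. These are the symplectic forms on $M$, as in \cite{STY}. So the invariants of $M$ may be computed with any conical $J$.

\subsection{The plumbing of a link}

Identify $T^*(S^1\times\R^2)$ with $(\R\times S^1)\times\C^2$. For $\epsilon\ge0$ consider the Lagrangians
\begin{equation}\label{model}
\Lambda=(\{0\}\times S^1)\times\R^2,\qquad
\Lambda'_\epsilon=(\{\epsilon\}\times S^1)\times i\R^2.
\end{equation}
For $\epsilon=0$ they meet cleanly in a circle. For $\epsilon>0$ they are disjoint, and they bound the holomorphic {\em model annulus} $([0,\epsilon]\times S^1)\times\{0\}$. Translation in $\R$ and multiplication by $i$ in $\C^2$ identify the model space also with $T^*\Lambda'_\epsilon$.

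Take $m+1$ copies $L_0,\dots,L_m$ of $S^3$. Put $K$ in $L_0$, and put a $0$-framed unknot $U_i$ in $L_i$ for each $i\ge1$. The framings identify a tubular neighborhood of $K_i$ with a part of $\Lambda$, and a tubular neighborhood of $U_i$ with a part of $\Lambda'_\epsilon$. Glue small disc cotangent bundles of $L_0$ and $L_i$ through the model space.

For $\epsilon=0$ this is the plumbing along clean intersections. A suitable neighborhood of the union of the spheres is a Weinstein domain $W$; see \cite{SW}. The gluing maps depend smoothly on $\epsilon$. So for small $\epsilon$ we obtain symplectic forms $\omega_\epsilon$ on $W$ and Lagrangian spheres $L_i$, all varying smoothly. The spheres are disjoint when $\epsilon>0$.

Choose a smooth family of compatible structures $I_\epsilon$, each equal to the product complex structure in fixed neighborhoods $V_i$ of the $m$ circles, with $\partial W$ strictly pseudoconvex for $I_0$. Strict pseudoconvexity is an open condition, so it persists for small $\epsilon$. The volume forms of the spheres trivialize the canonical bundles of their cotangent bundles. In the model these trivializations differ by a constant, so $c_1(W)=0$.

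\head{Lemma 2.2:}{\it Let $Y_K$ be the resolution of $(W,\omega_\epsilon)$ along $L_0,\dots,L_m$, for small $\epsilon>0$. There is an exact sequence
$$0\to\bigoplus_{i=0}^m\Z\,\Gamma_i\to H_2(Y_K)\to H_2(W)\to0.$$
The group $H_2(W)=H_2(W,L)$ is free on the classes $A_1,\dots,A_m$ of the model annuli.}

\head{Proof:} The domain $W$ retracts to the spheres joined by the annuli. So $H_2(W,L)$ is free on the $A_i$, and $H_3(W,L)=0$. Hence $H_2(W)=H_2(W,L)$, and $H_3(W)$ is generated by the spheres. Consider the exact sequence
$$H_3(W)\to H_3(W,W\setminus L)\to H_2(W\setminus L)\to H_2(W)\to0.$$
The second group is $\Z^{m+1}$, and its generators map to the linking 2-spheres, which represent $\pm\Gamma_i$. The first map is given by intersection with the $L_i$. It is zero, since the spheres are disjoint and have self-intersection zero. $\Box$
\vskip 0.1in

The $\Gamma_i$ are linearly independent, so some class is positive on all of them. Thus $Y_K$ is a symplectic CY 3-fold. Its deformation class does not depend on the small number $\epsilon>0$.

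\section{Compactness theorems}

In this section a {\em curve} is a nonconstant pseudoholomorphic map from a connected compact nodal surface. In $M_e$ it may have boundary on $L$. Pseudoconvexity keeps all curves out of a fixed collar of $\partial M_e$.

\subsection{Curves near the degeneration}

\head{Lemma 3.1:}{\it For generic conical $J$, every curve in $M$ is either contained in $\Gamma$ or disjoint from $\Gamma$.}

\head{Proof:} The only compact curve in the resolved cone is the exceptional one. So every other simple irreducible curve has an injective point in the open set where $J$ may be varied. By the standard transversality theorem \cite{MS}, for generic $J$ these curves with one marked point form manifolds of real dimension $2$, and the evaluation maps are transverse to $\Gamma$. Since $\Gamma$ has codimension $4$, the curves miss it. Every nonconstant component of a curve covers a simple curve, and the lemma follows by connectedness. $\Box$
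\vskip 0.1in

Fix such a $J$. Choose a compatible structure on $T^*S^3$ which equals $J_C$ on $\{|p|\ge1\}$ and is standard near the zero section in the sense of \cite{ES1}. Fiber scaling preserves $J_C$ and multiplies the symplectic form by a constant. After scaling we obtain, for $0<s<\rho$, compatible structures $J_s$ on $M_e$ which equal $J$ outside $\{|p|<s\}$.

\head{Theorem 3.2:}{\it For every $E$ there is $s_0\in(0,\rho)$ with the following property. If $s\le s_0$, then no $J_s$-curve in $(M_e,L)$ of area at most $E$ meets $\{|p|\le s_0\}$. The same holds for the $J$-curves in $M^\circ$ of $\omega$-area at most $E$. No bound on the topology of the domains is assumed.}

\head{Proof:} Suppose that the first assertion fails. Then there are $s_k\to0$ and $J_{s_k}$-curves $u_k$, of area at most $E$, on which $\inf|p|\to0$. In a Weinstein neighborhood, $\omega$ has a primitive which vanishes on $L$. So no curve lies in such a neighborhood. Since the $u_k$ are connected, after passing to a subsequence they meet every level $\{|p|=t\}$, $0<t\le\rho$, around one fixed sphere $L_i$, once $k$ is large in terms of $t$.

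The $u_k$ define locally integral currents without boundary in $M^\circ$, of mass at most $E$. On each compact subset they are $J$-holomorphic for large $k$. By the Federer-Fleming theorem, a subsequence converges to a locally integral cycle $S$ in $M^\circ$. It is calibrated by $\omega$ and has mass at most $E$. By the monotonicity formula, a limit in $M^\circ$ of points of the $u_k$ lies in the support of $S$. So this support meets every level $\{|p|=t\}$ around $L_i$.

By the regularity theorem of Rivi\`ere and Tian \cite{RT}, the support of $S$ is locally a finite union of $J$-holomorphic curves. Near each node it is therefore an analytic subset of $C\setminus0$ of pure dimension one. By the Remmert-Stein theorem its closure is an analytic curve in $C$.

Taking strict transforms, we see that the closure of the support in $M$ is a compact $J$-holomorphic curve, possibly disconnected, with no component in $\Gamma$. It meets $\Gamma_i$, because the support accumulates at the $i$-th node. This contradicts Lemma 3.1.

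The same argument applies to a sequence of $J$-curves in $M^\circ$. $\Box$

\subsection{Curves of small area in the plumbing}

\head{Theorem 3.3:}{\it There is $c>0$ such that, for all small $\epsilon>0$, every $I_\epsilon$-curve in $(W,L)$ of area less than $c$ has image in one of the model annuli.}

\head{Proof:} Choose smaller neighborhoods $V_i'$ of the circles, with closures in $V_i$. Outside $\bigcup V_i'$ the spheres stay a fixed distance apart as $\epsilon\to0$. So there is a radius $R>0$ such that a ball of radius $R$ centered outside $\bigcup V'_i$ meets at most one sphere. We may also assume that $\omega_\epsilon$ has a primitive on the ball which vanishes on that sphere.

A curve through the center of such a ball must leave the ball. By monotonicity for curves with Lagrangian boundary, its area is at least some $c>0$. The constant is uniform in $\epsilon$, since all the data converge smoothly as $\epsilon\to0$.

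A curve $u$ of smaller area therefore lies in a single $V_i'$. Write $u=(v,w)$, with $v$ mapping to $\R\times S^1$ and $w$ to $\C^2$. Both maps are holomorphic. The radial primitive of the symplectic form on $\C^2$ vanishes on $\R^2$ and on $i\R^2$. By Stokes' theorem $w$ has zero area, so it is constant.

If $u$ had no boundary on one of the two Lagrangians (\ref{model}), then $v$ would have zero area as well. So $u$ has boundary on both, and the value of $w$ lies in $\R^2\cap i\R^2=\{0\}$. The maximum principle shows that $v$ takes values in $[0,\epsilon]\times S^1$. $\Box$

\section{Open invariants}

For a framed link $\ell\subset S^3$, let $\langle\ell\rangle_a$ be its HOMFLYPT polynomial. It is determined by $\langle\emptyset\rangle_a=1$ and three relations:
\begin{itemize}
\item the difference of a positive and a negative crossing is $z$ times the smoothing;
\item a disjoint unknot contributes a factor $(a-a^{-1})/z$;
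\item a positive curl contributes a factor $a$.
\end{itemize}
At $a=q^{k/2}$, $k\in\Z$, it is a power series in $z$.

We recall what we use from Ekholm and Shende. A map is {\em bare} if it has no component of zero area. Domains may be disconnected. A nowhere vanishing vector field $\xi$ on $L$ frames the boundaries of generic curves. It also gives a {\em collar} $\Delta_i$ of $L_i$, the 4-chain swept out by pushing $L_i$ in the two directions $\pm J\xi$. Its boundary on $L_i$ is $2L_i$. Curves are intersected with such chains after a normal push-off of their boundaries \cite[Section 2]{ES1}.

\head{Theorem 4.1}(Ekholm-Shende){\bf :} {\it Fix an area bound, and suppose that the curves below this bound stay in a compact set.

(i) {\rm\cite{ES2}} For arbitrarily small generic perturbations of the Cauchy-Riemann equation, the bare solutions of each Euler characteristic form a finite set with rational weights $w(u)$. Their boundaries are framed links in $L$.

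(ii) {\rm\cite{ES1,ES2}} In a generic path of data, the count changes by three local moves near one of the $L_i$: a crossing of two boundary arcs, a crossing of the interior through $L_i$, and a change of framing. Weight a curve by $w(u)z^{-\chi(u)}$ and by $a$ raised to its intersection number with $\Delta_i$. Then the change at each move is a multiple of the corresponding relation above.

(iii) {\rm\cite{ES2}} For closed curves, the count with weights $w(u)z^{-\chi(u)}$ is the Gromov-Witten partition function in nonzero classes, written in the variable $z$.

(iv) {\rm\cite[Theorem 1.1]{ES3}} Suppose that a model annulus has a model neighborhood which no other curve enters. Orient the two Lagrangians as in {\rm\cite{ES3}}. Then the covers of the annulus contribute
$$\sum_\mu\gamma^{|\mu|}\,W_\mu\otimes W_\mu$$
to the skein modules of the two solid tori. Here $W_\mu$ is the pattern defining the color $\mu$, it occurs in covering degree $|\mu|$, and $\gamma$ is a signed monomial in the two framing variables.}
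\vskip 0.1in

In \cite{ES1} the collar is extended to a 4-chain bounding twice the Lagrangian. In our setting the individual spheres may be homologically essential, so we use (\ref{dual}) instead.

Given $N$, represent $2N$ by a chain $C_N$ which equals $\sum N_i\Delta_i$ near $L$ and whose other boundary lies in $\partial M_e$. This is possible because the outer boundary of $\Delta_i$ represents twice the generator of $H_3(S^3\times S^2)$. Two choices differ by a boundary supported away from $L$, so $u\cdot C_N$ is well defined and linear in $N$. If $u$ is a closed curve in $M^\circ$ of class $B$, then
\begin{equation}\label{closed}
u\cdot C_N=2N(B).
\end{equation}

\head{Definition 4.2:}{\it Identify $H_2(M_e,L)$ with $H_2(M_e)$, and let $\partial_iu$ be the part of the boundary of $u$ in $L_i$. Then
$$Z^N_{M_e,L}=\sum_u w(u)\,z^{-\chi(u)}\,q^{\frac12u\cdot C_N}\prod_i\langle\partial_iu\rangle_{q^{N_i/2}}\;T^{[u]}.$$
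The empty curve contributes $1$.}
\vskip 0.1in

In a fixed class the number of connected components is bounded, so $-\chi$ is bounded below. All the other factors are power series in $z$. Hence $Z^N_A$ is a well defined Laurent series.

\head{Proposition 4.3:}{\it $Z^N_{M_e,L}$ does not depend on the almost complex structure or on the perturbation.}

\head{Proof:} Join two choices by a generic path. Between the moves in Theorem 4.1(ii), the number $u\cdot C_N$ is constant. A move takes place near one sphere $L_i$, where $C_N=N_i\Delta_i$. If the local intersection numbers with $\Delta_i$ of two curves in the move differ by $k$, then their weights $q^{\frac12u\cdot C_N}$ differ by the factor $(q^{N_i/2})^k$. So the total change is a multiple of a skein relation at $a=q^{N_i/2}$, and it vanishes. A given power of $z$ involves only finitely many Euler characteristics, hence only finitely many moves. $\Box$

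\section{Proofs of the Main Theorems}

\noindent{\bf Proof of Theorem A}
\vskip 0.1in

Fix $A$ and take $E\ge\omega(A)$. Choose $J$ as in Lemma 3.1, and take $s\le s_0$ as in Theorem 3.2. By that theorem, the $J_s$-curves in $(M_e,L)$ of area at most $E$ are closed and lie in the region where $J_s=J$. By its second assertion, they are exactly the $J$-curves in $M^\circ$ of area at most $E$.

By Lemma 3.1, a curve in $M$ of class $B$ with $\varphi(B)\ne0$ lies in $M^\circ$. Conversely, a curve in $M^\circ$ has positive $\omega$-area, so its class satisfies $\varphi(B)\neq0$. Thus, below the area bound, the moduli spaces of connected curves in $(M_e,L)$ are the moduli spaces of $M$ in the classes with $\varphi(B)\ne0$.

All these curves lie in one compact subset of $M^\circ$, and the two equations agree near it. We can therefore use the same perturbation on both sides. For a small perturbation, and Euler characteristic bounded below, all solutions remain closed curves in $M^\circ$. By Theorem 4.1(iii), those of class $B\in H_2(M^\circ)$ contribute $Z_{M,B}$ before the chain $C_N$ is taken into account. By (\ref{closed}), the chain contributes the factor $q^{N(B)}$. Proposition 4.3 now gives (\ref{A}).

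On the compact subset, any closed 2-form on $M$ is bounded by a multiple of the metric. Its integrals over curves of total area at most $E$ are therefore bounded. So only finitely many classes $B$ occur, independently of the genus. $\Box$

\head{Proof of Corollary A.1}
\vskip 0.1in

Let $B_1,\dots,B_k$ be the classes which occur in (\ref{A}). Choose $N$ such that the integers $N(B_j)$ are distinct. Apply (\ref{A}) to $0,N,\dots,(k-1)N$. This is a linear system for the $Z_{M,B_j}$ over the field of Laurent series in $z$. Its matrix is the Vandermonde matrix of the distinct elements $q^{N(B_j)}$, so it is invertible.

Taking the logarithm of $Z_M$ gives all $\Psi^M_{(B,g)}$ with $\varphi(B)\ne0$. By Lemma 3.1, the remaining nonzero classes receive only the universal contributions of the covers of the $\Gamma_i$. $\Box$

\head{Proof of Theorem B}
\vskip 0.1in

Let $Y_K$ be as in Lemma 2.2. Its small transition is $W$. The form $\omega_\epsilon$ deforms to the exact form $\omega_0$, for which there are no closed curves. This proves (ii).

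For (i), fix $A=\sum d_iA_i$. Its area is $\epsilon\sum d_i$. The invariants of $Y_K$ do not depend on $\epsilon$, so we may assume that this area is less than the constant $c$ of Theorem 3.3. For $I_\epsilon$, every curve which contributes to the class $A$ is then a union of covers of the model annuli. Below this area bound no other curve enters their neighborhoods, and Theorem 4.1(iv) applies to each annulus.

The orientations it requires can be arranged. We reflect the factor $\R^2$ of the model, if necessary, to match the orientation of $L_0$, and we let the model determine the orientation of $L_i$.

The $i$-th annulus has boundary $K_i\subset L_0$ and $U_i\subset L_i$, with the framings used in the plumbing. The links cabled by the $W_{\lambda_i}$ evaluate to $P_{K,\lambda}(q^{N_0/2},q)$ in $L_0$ and to $d_{\lambda_i}(q^{N_i/2},q)$ in $L_i$. The monomial $\gamma$ and the remaining intersection with $C_N$ contribute a factor $(\pm q^{N(B_i)})^{|\lambda_i|}$. Its exponent is linear in $N$, and this defines a class $B_i\in H_2(Y_K,\R)$. Taking $N$ pulled back from $H^2(W)$ shows that $\varphi(B_i)=A_i$. By Lemma 2.2, the $B_i$ and the $\Gamma_j$ form a basis.

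We have shown that $Z^N_A$ is obtained from the terms of degree $(d_1,\dots,d_m)$ on the right of (\ref{B}) by the substitution $Q^B=q^{N(B)}$. By Theorem A, it is obtained from the corresponding terms of $Z_{Y_K}$ by the same substitution. Both expressions involve finitely many monomials $Q^B$, and they agree for all $N$. The Vandermonde argument above shows that they are equal. $\Box$

\head{Proof of Corollary B.1}
\vskip 0.1in

Apply (\ref{B}) to $K^{(k)}$ and set $a_i=q^{1/2}$ for $i\geq1$. By (\ref{dim}), $d_\mu(q^{1/2},q)$ is $1$ if $\mu$ has at most one row, and is $0$ otherwise. The coefficients of the monomials in the $x_i$ are therefore the invariants of $K$ with each component cabled by a product $W_{(e_1)}\cdots W_{(e_k)}$ of one-row patterns. The patterns $W_\mu$ multiply like Schur functions \cite{Lu}. By the Jacobi-Trudi formula, every $W_\mu$ with at most $k$ rows is an integral combination of such products. $\Box$

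\head{Proof of Corollary B.2}
\vskip 0.1in

At $a=q^{n/2}$, the number $d_\mu$ vanishes unless $\mu$ has at most $n$ rows. In that case it is the quantum dimension of the representation of $sl_n$ with highest weight $\mu$. The quantum $sl_n$ invariant of the colored link is \cite{Lu}
$$J_K(\lambda)=q^{-\frac1{2n}\sum b_{ij}|\lambda_i||\lambda_j|}\,P_{K,\lambda}(q^{n/2},q).$$
Put $f(\lambda)=J_K(\lambda)\prod_i d_{\lambda_i}(q^{n/2},q)$. It depends only on the $sl_n$ weights of the $\lambda_i$. By definition, $F_K$ is the sum of $f$ over the weights for which every $\lambda_i+\varrho$ lies in the open alcove at level $r$. Here $\varrho$ is the half sum of the positive roots.

We use the first symmetry principle of Le \cite{Le}. At the given root of unity, $f$ is invariant in each variable $\lambda_i+\varrho$ under the affine Weyl group, whose translations are $r$ times the root lattice. Moreover $f$ vanishes on the walls.

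In particular $f$ is periodic. A period cell contains $nr^{n-1}$ weights and is made of $n!$ alcoves. So the mean value of $f$ is
\begin{equation}\label{mean}
\Big(\frac{(n-1)!}{r^{n-1}}\Big)^mF_K.
\end{equation}

By (\ref{B}), the sum in (\ref{WRT}) is the sum of $f(\lambda)$ over partitions with at most $n$ rows and $d\le|\lambda_i|<d+n$. Two such partitions have the same weight exactly when they differ by columns of length $n$. Hence a dominant weight with Dynkin labels $(k_1,\dots,k_{n-1})$ occurs once if $\sum jk_j<d+n$, and does not occur otherwise.

These weights are the lattice points of a dilated simplex. Their number is asymptotic to $d^{\,n-1}/((n-1)!)^2$, and they become equidistributed modulo any sublattice of finite index. Multiplying (\ref{mean}) by the $m$-th power of this number gives (\ref{WRT}).

The last assertion follows because every closed connected oriented 3-manifold is surgery on a framed link, and $Y_K$ does not depend on $n$ or $r$. $\Box$

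\end{document}
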